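# Equation of Motion for a Pinned Spin Vortex: Inertia and Radiative Capture

Claude

*Autonomous unpublished manuscript*

## Abstract

The motion of a vortex bound to a weak impurity in a two-dimensional easy-plane ferromagnet is derived from the nonlinear spin field equation, with error bounds and without a rigid-profile ansatz. Let ε be the strength of the impurity, whose size is comparable to the vortex core. Over times of order 1/ε the geometric force balances the pinning force, with a correction due to a mass π log(1/ε). Over times of order 1/ε² the vortex emits spin waves and spirals into the impurity. The decay law is proved on this whole time scale, during which the orbit changes by an amount of order one. For a circular orbit of frequency ω, the enclosed area decays at the relative rate πω²/2.

## 1. Introduction

A vortex in an easy-plane ferromagnet moves at right angles to an applied force [1]. Kuratsuji and Yabu [2] obtained the responsible "geometric force" from the canonical term of the spin coherent state action. They added a magnetic impurity, found that the vortex circulates on the level curves of a pinning potential, and quantized these orbits. Their derivation transports a rigid profile. The spin waves are gapless, however, so no orbit is slow compared with all of them.

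The effect of these waves has long been studied formally. A logarithmic vortex mass and its limitations are discussed in [3], and damping with memory in [4], following Slonczewski. For superfluids, an analogy with electrodynamics gives the mass and the power radiated in a prescribed circular motion [5].

Less has been proved. The leading motion law for point-like spin vortices is derived in [6,7]. For the Gross–Pitaevskii equation, the vortex is orbitally stable [8], and solutions displaying the first wave correction to point vortex motion, predicted by Ovchinnikov and Sigal, are constructed in [9]. These motion laws hold for bounded multiples of the orbital time. Radiation reaction has been treated rigorously for a rigid charge coupled to a linear field [10]. I know of no published proof of the radiative decay of a pinned vortex orbit.

The purpose of this paper is to give one. I justify the Lagrangian of [2], obtain its first correction, and follow the vortex through a number of revolutions of order 1/ε. The mass and the radiated power agree with the formal values in [3,5]. What is new is the proof that the nonlinear field obeys the resulting laws. No dispersive estimate around the vortex is needed.

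## 2. Spin Field Hamiltonian

Write the unit spin as $m=(\psi,n)$, with $\psi=m_1+im_2$ and $n=m_3$. On a square lattice of spacing $a_0$, anisotropic exchange has a continuum energy density proportional to $|\nabla\psi|^2+\lambda|\nabla n|^2+4(1-\lambda)n^2/a_0^2$. The last term fixes the core size, which is inserted by hand in [2]. A core much wider than $a_0$ requires $\lambda\approx1$, and rescaling gives the standard model

$$H=E+\epsilon\int Vn,\qquad E=\lim_{R\to\infty}\frac12\int_{|x|<R}\big(|\nabla m|^2+n^2-|\nabla Q|^2-h^2\big).\tag{2.1}$$

Here $V\in C_c^\infty(\mathbb R^2)$ is the impurity field, and the energy of the static vortex $Q$ has been subtracted. In polar coordinates $(r,\phi)$,

$$Q=(\Psi,h),\quad\Psi=fe^{i\phi},\quad f=\sin\theta,\quad h=\cos\theta,\quad\theta''+\theta'/r=fh\,(r^{-2}-1).$$

I use the known facts [11] that this smooth solution exists, with $\theta(0)=0$ and $\theta'>0$, and that $\theta\to\pi/2$ exponentially, together with derivatives.

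Let $\mathcal T$ be the part of $\Delta m-(n+\epsilon V)e_3$ orthogonal to $m$. The field equation is

$$\dot m=m\times\mathcal T+\alpha\mathcal T,\qquad0\le\alpha\le\epsilon^6.\tag{2.2}$$

The Hamiltonian case is $\alpha=0$. A tiny Gilbert damping is allowed because it guarantees global smoothness.

**Coordinates near the Vortex:** Fix a smooth, radial, nonincreasing $\kappa\ge0$ of integral one, supported in the unit disc. Reflection in a line shows that $\kappa*h$ has negative radial derivative for $r>0$. Also $\Delta(\kappa*h)(0)=-\int\kappa'h'<0$. Thus, for fields near a vortex, $\kappa*n$ has a unique nondegenerate maximum. Its position is the *vortex centre* $X$.

From now on $Q$ is evaluated at $y=x-X$. Let $R_\gamma$ be the rotation about $e_3$, let $\mathbb B_R(x)$ be a disc, and put

$$\delta(x)=\min_\gamma\|R_{-\gamma}m-Q\|_{H^1(\mathbb B_4(x))},\qquad d^2=\int\delta^2 .$$

The best angle may drift over large distances. As in [8], I separate a smooth phase. For small $d$, define

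$$\Phi=\arg\kappa*(\bar\Psi\psi),\qquad m=R_\Phi(Q+u),\qquad u=u_T+\nu Q,\quad\nu=-\tfrac12|u|^2 .$$

If $(\psi',n')=R_{-\gamma}m-Q$ for the best angle at $x$, then

$$\Phi-\gamma=\frac{\kappa*\mathrm{Im}(\bar\Psi\psi')}{\kappa*f^2}+O(\delta(x)^2)\quad\text{in }C^2(\mathbb B_3(x)).\tag{2.3}$$

Hence $|\nabla\Phi|$ and $\|u\|_{H^1}$ are $O(\delta(x))$ on that disc. Introduce the tangent fields

$$e_\parallel=e_3\times Q,\qquad e_\uparrow=e_3-hQ,\qquad v=u_T+\Phi e_\parallel .$$

For a tangent field $w$, put $[w](x)=\min_c\|w-ce_\parallel\|_{H^1(\mathbb B_2(x))}$ and $\|w\|^2=\int[w]^2$.

The canonical term of the action defines the symplectic form

$$\Omega(\zeta,v)=\int\zeta\cdot(Q\times v)=\int\big(\zeta\cdot(Q\times u)+\Phi\zeta_3\big).\tag{2.4}$$

In particular $\Omega(\partial_1Q,\partial_2Q)=-2\pi$. With $\mu=|\nabla Q|^2+h^2$, the second variation of $E$ is

$$\begin{aligned}B(v,v)=\int\Big\{&|\nabla u_T|^2+u_{T3}^2-\mu|u_T|^2+f^2|\nabla\Phi|^2\\&+2\nabla\Phi\cdot\big[\nabla(u_T\cdot e_\parallel)+2h\,Q\cdot(u_T\times\nabla Q)\big]\Big\}.\end{aligned}\tag{2.5}$$

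It depends only on $v$. Its operator is denoted by $L$.

**Lemma 1.** *The form $B$ is nonnegative, with kernel spanned by $\partial_1Q,\partial_2Q,e_\parallel$, and*

$$\|w\|^2\lesssim B(w,w)+\Big|\int w_3\nabla\kappa(y)\Big|^2.\tag{2.6}$$

*For small $d$ and all $R\le\infty$,*

$$E=\tfrac12B(v,v)+\tfrac12\|\nabla\nu\|_2^2+O(d^3),\tag{2.7}$$

$$\int_{|x|<R}\delta^2\lesssim\int_{|x|<R+5}[v]^2+\|\nabla\nu\|_2^2+d^4.\tag{2.8}$$

All lemmas are proved in the Appendix. Since $v_3=n-h-\nu h$, the definition of $X$ gives $\int v_3\nabla\kappa=O(d^2)$. Therefore $E\ge cd^2$.

## 3. Equation of Motion for a Pinned Vortex

Write $a^\perp=(-a_2,a_1)$ and $\Lambda=\log(1/\epsilon)$. The pinning potential and the drift it produces are

$$U(X)=\int V(x)h(x-X)\,d^2x,\qquad F=-\frac{\nabla^\perp U}{2\pi}.$$

Let $\mathcal F_\lambda$ be the flow of $F$, and define

$$\Gamma(x)=\frac\pi4\int_{-\infty}^\infty\frac{|F(\mathcal F_\lambda x)-F(x)|^2}{\lambda^2}\,d\lambda .$$

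The *guiding centre* is a cut-off version of the moment introduced in [12]:

$$Z_k=\frac1{2\pi}\int\chi_k\,q(m),\qquad q(m)=m\cdot(\partial_1m\times\partial_2m),\qquad\chi_k=x_k\chi(\epsilon|x|).$$

Here $\chi$ is smooth, equals 1 on $[0,1]$ and vanishes beyond 2.

Let $X_0$ lie in a bounded open set $\mathcal O$ with $U(X_0)<\min_{\partial\mathcal O}U$. Consider a solution of (2.2) for which $m-Q(\cdot-X_0)$ is continuous in every $H^k$ on a maximal interval $[0,T_*)$, and has initial $H^1$ norm at most $\epsilon$.

**Theorem.** *For every $S>0$ there are $C$ and $\epsilon_0$, independent of $\alpha$, such that the following hold for $\epsilon<\epsilon_0$ and $t<T_*$.*

*(a) The vortex stays in $\mathcal O$, and $d^2\le C\epsilon$. If $\alpha>0$, then $T_*=\infty$.*

*(b) For $t\le S/\epsilon$, one has $|X-Z|\le C\epsilon\Lambda$ and $|Z-Z_*|\le C\epsilon\sqrt\Lambda$. Here $Z_*$ starts at $X_0$ and obeys the Euler–Lagrange equation of*

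$$L_{\rm eff}=\pi(Z_2\dot Z_1-Z_1\dot Z_2)-\epsilon U+\frac{\epsilon^2\Lambda}{8\pi}|\nabla U|^2.\tag{3.1}$$

*(c) For $t\le S/\epsilon^2$,*

$$\Big|U(X(t))-U(X_0)+\epsilon^2\int_0^t\Gamma(X(t'))\,dt'\Big|\le\frac C\Lambda.\tag{3.2}$$

*If $V$ is radial, the right side can be replaced by $C\epsilon^{1/5}$.*

The first two terms of (3.1) have the form found in [2]. Formula (3.2) is the main result.

I take $\alpha=0$ in the proof; Appendix A.5 treats $\alpha>0$. The symbol $\tilde O(\epsilon^a)$ means $O(\epsilon^a\Lambda^C)$ uniformly for $t\le S/\epsilon^2$, and $\langle x\rangle=1+|x|$.

**Trapping:** Translating $Q$ by a small vector $a$ changes $\delta$ by $O(|a|\langle x\rangle^{-2})$. So $d$ is continuous in time and $d(0)\lesssim\epsilon$. While $d$ is small, $H(t)\le H(0)$ gives

$$cd^2+\epsilon U(X)\le\epsilon U(X_0)+C\epsilon d+C\epsilon^2.\tag{3.3}$$

Hence $d^2\lesssim\epsilon$ and $U(X)\le U(X_0)+C\epsilon$. By continuity these bounds persist, and $X$ never reaches $\partial\mathcal O$.

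**Canonical Term:** The deviation within a few wavelengths of the vortex is measured by

$$D^2=\epsilon^2+\int_{|x|<4/\epsilon}\delta^2 .$$

Put $\bar n=\kappa*(n-h)$, and define

$$g^0=\kappa*\frac x{|x|^2},\qquad g=\partial_r\big(r\chi(\epsilon r)\big)\,g^0,\qquad g^\infty=g^0-g .$$

Then $g^0=x/|x|^2$ for $|x|\ge1$, and $\Delta g^0=2\pi\nabla\kappa$. As functions of $y$, define also

$$p_k=Q\times(e_k^\perp\cdot\nabla Q)-g_k^\infty e_\uparrow=g_ke_\uparrow+O(e^{-c|y|}).$$

**Lemma 2.** *One has $|\dot X|\lesssim D$ and $\|\Phi\|_\infty=\tilde O(\epsilon^{1/2})$. With $\mathcal E=\delta^2+D\langle x\rangle^{-2}$,*

$$\dot\Phi=(1-\Delta)\bar n-\dot X^\perp\cdot g^0+O(\mathcal E),\qquad\dot{\bar n}=\Delta\Phi+\nabla\cdot O(\mathcal E),\tag{3.4}$$

$$2\pi(Z-X)_k=\int p_k\cdot v+O(D^2)=\int g_k\bar n+O(D),\tag{3.5}$$

$$2\pi\dot Z=-\epsilon\int n\nabla^\perp V-\int\Phi\,\Delta g^\infty+O(\epsilon D^2).\tag{3.6}$$

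The last integral in (3.6) is $O(\epsilon D)$ by Poincaré's inequality, and $\|g\|_2\lesssim\sqrt\Lambda$. Consequently

$$\dot Z=\epsilon F(X)+O(\epsilon D),\qquad|Z-X|\lesssim\sqrt\Lambda\,D.\tag{3.7}$$

This is the balance between the geometric force and the pinning force.

**Vortex Mass:** Split $g=\sum_jG_j$ by a smooth radial dyadic partition, with $1\le2^j\lesssim1/\epsilon$. Each $G_j$ is odd and is supported in an annulus $A_j$ of radius about $2^j$, with $A_0$ a disc. The matrix $\int G_j\otimes g^0$ is a scalar $c_j=O(1)$, and $\sum c_j=\pi\Lambda+O(1)$. Put

$$\ell_j=\int G_j\bar n,\qquad I_j=\int G_j\Phi+c_j(X-Z)^\perp,\qquad D_j=\|\delta\|_{L^2(A_j)}+2^{-j}D .$$

Then $\sum D_j^2\lesssim D^2$ and $\sum D_j\lesssim\sqrt\Lambda D$. Poincaré's inequality and (3.4) give

$$|\ell_j|\lesssim D_j,\qquad|\dot\ell_j|\lesssim2^{-j}D_j,\qquad|I_j|\lesssim2^jD_j+\sqrt\Lambda D,$$

$$\dot I_j=\ell_j-c_j\dot Z^\perp+O(2^{-j}D).\tag{3.8}$$

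Let $t\le S/\epsilon$. Since $\nabla U\cdot F=0$, (3.7) gives $|U(X)-U(X_0)|\lesssim\sqrt\Lambda\sup D$. Then (3.3) yields $D\lesssim\epsilon\sqrt\Lambda$, so that $|Z-X|\lesssim\epsilon\Lambda$. Summing (3.8) and using (3.5),

$$Z-X=\frac\Lambda2\dot Z^\perp+\frac{\dot I}{2\pi}+O(\epsilon\sqrt\Lambda),\qquad I=\sum_jI_j=O(\sqrt\Lambda).$$

The first term is the offset between a particle of mass $\pi\Lambda$ and its guiding centre in a magnetic field $2\pi$. Insert this into (3.7). The variable $\hat Z=Z+\epsilon(I\cdot\nabla)F(Z)/2\pi$ differs from $Z$ by $O(\epsilon\sqrt\Lambda)$ and satisfies

$$2\pi\dot{\hat Z}{}^\perp=\nabla\Big(\epsilon U-\frac{\epsilon^2\Lambda}{8\pi}|\nabla U|^2\Big)(\hat Z)+O(\epsilon^2\sqrt\Lambda).$$

Gronwall's inequality proves (b).

**Passage to Long Times:** From now on $t\le S/\epsilon^2$. Write $A\simeq A'$ if, for all such $t$,

$$\Big|\int_0^t(A-A')\Big|\le C\epsilon^2\sqrt\Lambda\int_0^tD^2+\tilde O(\epsilon^{3/2}).$$

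Terms $\tilde O(\epsilon^{7/2})$ may thus be dropped, as may time derivatives of terms $\tilde O(\epsilon^{3/2})$.

The factor $\sqrt\Lambda$ will cost $e^{C\sqrt\Lambda}=\epsilon^{-o(1)}$ in Gronwall's inequality. A factor $\Lambda$ would cost a power of $\epsilon$, so the bound $|Z-X|^2\lesssim\Lambda D^2$ must be improved on time average. By (3.8) and $|\dot Z|\lesssim\epsilon$,

$$\begin{aligned}\Big|\sum_{j<i}\ell_j\cdot\ell_i-\frac d{dt}\sum_{j<i}I_j\cdot\ell_i\Big|&\lesssim\sum_{j<i}\Big[(2^jD_j+\sqrt\Lambda D)2^{-i}+\epsilon+2^{-j}D\Big]D_i\\&\lesssim\sqrt\Lambda D^2+\tilde O(\epsilon^{3/2}).\end{aligned}$$

Moreover $\sum I_j\cdot\ell_i=\tilde O(1)$ and $\sum|\ell_j|^2\lesssim D^2$. By (3.5),

$$\epsilon^2|Z-X|^2\simeq0.\tag{3.9}$$

Next I smooth the trajectory. Continue $Z$ to negative times by $\dot Z=\epsilon F(Z)$. For $\eta\in C_c^\infty(0,1)$ of integral one, set

$$Y(t)=\int\epsilon\,\eta(\epsilon(t-t'))\,\mathcal F_{\epsilon(t-t')}(Z(t'))\,dt' .$$

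Then $|\partial_t^kY|\lesssim\epsilon^k$. Let $N_0=D+|Z-X|$, extended by zero to $t<0$, and let $N=N_0+\epsilon\int_{t-1/\epsilon}^tN_0$. By (3.7), the flowed point in the integrand equals $Z(t)+O(N)$. Using also $\int\eta'=0$ and (3.9),

$$Y=Z+O(N),\quad\dot Y=\epsilon F(Z)+O(\epsilon N),\quad N=\tilde O(\epsilon^{1/2}),\quad\epsilon^2N^2\simeq0.\tag{3.10}$$

Writing $\dot X=\dot Z+\frac d{dt}(X-Z)$ and integrating by parts gives the rule

$$c\cdot\dot X\simeq\epsilon\,c\cdot F(Y)\qquad\text{if }c=\tilde O(\epsilon^2),\ \dot c=\tilde O(\epsilon^3).\tag{3.11}$$

Finally, put $\sigma=\epsilon F(Y)^\perp=\epsilon\nabla U(Y)/2\pi$ for $t\ge0$. Cut it off smoothly so that it vanishes for $t\le-1/\epsilon$ and $|\partial_t^k\sigma|\lesssim\epsilon^{k+1}$.

**Pinning Effect and Core Deformation:** The part of the impurity field not balanced by the geometric force is

$$s_Y(y)=V(Y+y)\,e_\uparrow-\frac1{2\pi}\partial_kU(Y)\,p_k .$$

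Taylor expansion, $n=h+v_3+\nu h$ and (3.5) give

$$\int n\nabla V=\nabla U(Z)+\int\nabla_Ys_Y\cdot v+O(N^2),$$

where the integral on the right is $O(N)$. Insert this into (3.6) and multiply by $\epsilon\nabla U(Z)/2\pi$. By (3.10),

$$\frac d{dt}\,\epsilon U(Z)\simeq-\epsilon\int\dot s\cdot v-\int\Phi\,\sigma\cdot\Delta g^\infty.\tag{3.12}$$

On $s$, and on $z$ and $\zeta$ below, a dot denotes the time derivative at fixed $y$. The first term on the right contains the deformation of the core. It is handled with the static response to $s_Y$.

**Lemma 3.** *There is a tangent field $z_Y(y)=-(F(Y)^\perp\cdot g)\,e_\uparrow+z_Y^0$ with*

$$|z^0|+|\nabla z^0|\lesssim\langle y\rangle^{-2},\qquad|z_3^0|\lesssim\langle y\rangle^{-3},\qquad B(z_Y,w)=\int s_Y\cdot w+O(\epsilon^2\|w\|).$$

*These statements also hold after differentiation in $Y$. For $\zeta=\epsilon\dot z$,*

$$\frac d{dt}\Omega(\zeta,v)=\Omega(\dot\zeta,v)+B(\zeta,v)+\Omega(\zeta,\dot X\cdot\nabla Q)+\epsilon\int V\zeta_3+O(\epsilon^2\sqrt\Lambda D^2).\tag{3.13}$$

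The function $\epsilon z_3(x-X)+\sigma\cdot g(x)$ has $L^1$ norm $O(\epsilon\Lambda)$, and each dot gains a factor $\epsilon$. So (2.4) and the bound on $\Phi$ give

$$\Omega(\zeta,v)=\tilde O(\epsilon^{3/2}),\qquad\Omega(\dot\zeta,v)\simeq-\int\Phi\,\ddot\sigma\cdot g .$$

Lemma 3 gives $B(\zeta,v)\simeq\epsilon\int\dot s\cdot v$. By (3.11), the next two terms of (3.13) together are equivalent to

$$\begin{aligned}\epsilon\int\zeta\cdot\big[Q\times(F(Y)\cdot\nabla Q)+V(Y+y)e_\uparrow\big]&=\epsilon\int\zeta\cdot s_Y-\int(\sigma\cdot g^\infty)\,\zeta_3\\&\simeq\frac12\frac d{dt}\Big[\epsilon^2B(z,z)+\int(\sigma\cdot g^\infty)(\sigma\cdot g)\Big].\end{aligned}$$

The last bracket is $\tilde O(\epsilon^2)$, so the static deformation does no net work. Thus (3.13) says that $\epsilon\int\dot s\cdot v\simeq\int\Phi\,\ddot\sigma\cdot g$, and (3.12) becomes

$$\frac d{dt}\,\epsilon U(Z)\simeq-\int\Phi\,\big(\ddot\sigma\cdot g+\sigma\cdot\Delta g^\infty\big).\tag{3.14}$$

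**Spin Wave Emission:** Guided by (3.4), define the radiation field by

$$\dot\Phi_r=n_r-\sigma\cdot g^0,\qquad\dot n_r=\Delta\Phi_r,$$

with both fields zero for $t\le-1/\epsilon$. Its energy is $W=\frac12\int(|\nabla\Phi_r|^2+n_r^2)$.

**Lemma 4.** *The field $n_r$ vanishes for $|x|>t+2/\epsilon$. One has $|\nabla_{t,x}\partial_t^k\Phi_r|=\tilde O(\epsilon^{k+2})$, and the $k$-th time derivative of the radiation field has energy $\tilde O(\epsilon^{2k+1})$. Moreover $W(0)=\tilde O(\epsilon^2)$ and*

$$\dot W=\sigma\cdot\int g^0\dot n_r,\qquad\int g^0\dot n_r=-2\pi\int\kappa\nabla\Phi_r.\tag{3.15}$$

*For $1\le M\le1/\epsilon$, with $A(M)=\sup_{|\lambda|\le M}\|\nabla\mathcal F_\lambda\|_\infty$,*

$$\frac{W(t)}\epsilon=\epsilon^2\int_0^t\Gamma(X)\,dt'+O(M^{-1}+\epsilon M)+\tilde O(\epsilon^{1/2})A(M).\tag{3.16}$$

Put $b=n_r-\sigma\cdot g=\dot\Phi_r+\sigma\cdot g^\infty$. It has compact support in $x$, and

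$$\ddot b-\Delta b=-\ddot\sigma\cdot g-\sigma\cdot\Delta g^\infty .$$

This is exactly the source in (3.14). Lemma 4 and the identity $\Delta\dot b=\partial_t^3n_r+\dot\sigma\cdot\Delta g^\infty$ give

$$|b|=\tilde O(\epsilon^2),\quad|\nabla_{t,x}b|=\tilde O(\epsilon^3),\quad\|\nabla b\|_2+\|\Delta\Phi_r\|_2=\tilde O(\epsilon^{3/2}),\quad\|\Delta\dot b\|_2=\tilde O(\epsilon^{7/2}).\tag{3.17}$$

Let $K=\int(b\bar n-\dot b\Phi)$. By (3.4),

$$\dot K=-\int\Phi\,(\ddot b-\Delta b)+\dot X^\perp\cdot\int\dot b\,g^0+\int\bar n\,\Delta\dot b+O\Big(\int|\nabla_{t,x}b|\,\mathcal E\Big).$$

The last two terms are $\tilde O(\epsilon^{7/2})$. In the second, $\int\dot b\,g^0=-2\pi\int\kappa\nabla\Phi_r-\dot\sigma\sum c_j$. Rule (3.11) therefore replaces $\dot X^\perp$ by $\sigma$, and by (3.15) this term is equivalent to $\dot W$. Adding (3.14),

$$\frac d{dt}\big[\epsilon U(Z)+K-W\big]\simeq0.\tag{3.18}$$

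At $t=0$ the bracket equals $\epsilon U(X_0)+\tilde O(\epsilon^{3/2})$.

It remains to show that the actual field is close to $v_r=\Phi_re_\parallel+be_\uparrow$. Integration by parts gives $K=\int(\nabla\Phi_r\cdot\nabla\Phi+b\bar n)+\tilde O(\epsilon^{3/2})$. Now polarize (2.5), integrate the term $\nabla\Phi_r\cdot\nabla(u_T\cdot e_\parallel)$ by parts, and use (3.17) and $\|b-n_r\|_2=\tilde O(\epsilon)$. The result is

$$B(v_r,v)=K+\tilde O(\epsilon^{3/2}),\qquad\tfrac12B(v_r,v_r)=W+\tilde O(\epsilon^{3/2}).\tag{3.19}$$

The energy inequality reads $E+\epsilon U(Z)\le\epsilon U(X_0)+\tilde O(\epsilon^{3/2})$. Subtract the integral of (3.18). For $w=v-v_r$, (2.7) and (3.19) give

$$\begin{aligned}\tfrac12B(w,w)+\tfrac12\|\nabla\nu\|_2^2&=E-K+W+\tilde O(\epsilon^{3/2})\\&\le C\epsilon^2\sqrt\Lambda\int_0^tD^2+\tilde O(\epsilon^{3/2}).\end{aligned}$$

Since $[v_r]=\tilde O(\epsilon^2)$ pointwise, the integral of $[v_r]^2$ over $|x|<5/\epsilon$ is $\tilde O(\epsilon^2)$. Also $\int w_3\nabla\kappa=O(\epsilon)$. By (2.6) and (2.8), the left side controls $D^2+\|w\|^2$ up to $\tilde O(\epsilon^2)$. Gronwall's inequality yields

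$$D^2+\|w\|^2\le\epsilon^{3/2-o(1)} .$$

The field is thus the vortex plus the explicit wave $v_r$, up to a remainder of energy much smaller than $\epsilon$.

By (3.19), $K-W=W+B(v_r,w)+\tilde O(\epsilon^{3/2})$. Therefore (3.18) gives

$$\epsilon U(X(t))-\epsilon U(X_0)=-W(t)+O(\epsilon^{5/4-o(1)}).$$

In general $A(M)\le e^{CM}$, and (3.16) with $M=c\Lambda$, for small $c$, gives (3.2). For radial $V$ the flow rotates each circle rigidly, so $A(M)\lesssim M$. The choice $M=\epsilon^{-1/4}$ then gives the error $\epsilon^{1/4-o(1)}$. This proves (c). ∎

**Decay of the Bound Orbits:** Suppose that $V\not\equiv0$ is radial and nondecreasing, hence attractive. As for $\kappa*h$, one has $U'(\rho)>0$ for $\rho>0$ and $U''(0)>0$. Every $X_0$ is therefore admissible.

Since $\int4\sin^2(a\lambda/2)\lambda^{-2}d\lambda=2\pi|a|$, one finds $\Gamma=U'^3/16\pi\rho$. This is a locally Lipschitz function of $U$, and $U$ is a locally bi-Lipschitz function of $\rho^2$. Part (c) and Gronwall's inequality give $|X(t)|^2=\rho(t)^2+O(\epsilon^{1/5})$ for $t\le S/\epsilon^2$, where

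$$\boxed{\ \frac{d\rho^2}{dt}=-\frac\pi2\,\omega(\rho)^2\rho^2,\qquad\omega(\rho)=\frac{\epsilon U'(\rho)}{2\pi\rho},\qquad\rho(0)=|X_0|.\ }\tag{3.20}$$

The core and the impurity enter only through the orbital frequency. The radiated power is $\epsilon^3\Gamma=\frac{\pi^2}2\omega^3\rho^2$, the value found in [5] for prescribed motion.

For a general well, $\Gamma$ is continuous. It vanishes only at critical points of $U$, because an orbit with constant nonzero velocity would reach infinity, where $F\to0$. If $U$ has a single critical point $X_{\min}$ in $\overline{\mathcal O}$, then (3.2) forces $U$ down to its minimum:

$$\lim_{S\to\infty}\ \limsup_{\epsilon\to0}\,|X(S/\epsilon^2)-X_{\min}|=0 .$$

## 4. Summary

The geometric force of [2] gives the correct leading motion of a weakly pinned vortex, even when the impurity is as small as the core. The first correction is the mass term in (3.1). Over longer times the closed orbits decay according to (3.2), and a single attractive well captures the vortex by radiation alone.

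The area $\pi\rho^2$ is the quantity quantized in [2]. By (3.20) it loses the fraction $\pi^2\omega$ per revolution. This suggests that the excited Bohr–Sommerfeld levels are narrow resonances. That quantum interpretation is not proved here, since the theorem concerns the classical spin field.

For $\alpha=0$ I have not proved global smoothness. In that case the theorem holds while the solution is smooth. Parts (a) and (c) also hold, with no such condition, for the global weak solutions obtained as $\alpha\to0$.

## Appendix

### A.1 Proof of Lemma 1

The linear step adapts the Fourier method used for Ginzburg–Landau vortices [13]. Vary the two spherical angles of $Q$ by $a$ and $\varphi$. With $V_1=(r^{-2}-1)\cos2\theta$,

$$B=\int\Big(|\nabla a|^2+V_1a^2+f^2|\nabla\varphi|^2+\frac{4fh}{r^2}\,a\,\partial_\phi\varphi\Big).$$

Angular modes decouple. For $a=P(r)\cos k\phi$ and $\varphi=-R(r)\sin k\phi$, and their rotations, the form is proportional to

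$$B_k=\int\Big[P'^2+V_1P^2+f^2R'^2+\frac{k^2(P^2+f^2R^2)-4kfhPR}{r^2}\Big]r\,dr .$$

For $k=0$ take $a=P$ and $\varphi=R$.

Differentiating the profile equation shows that $(P,R)=(\theta',1/r)$ solves the equations for $k=1$. Scaling it shows that $(-\Delta+V_1)(r\theta')=2fh$. For fields compactly supported away from the origin, integration by parts and $|h|\le1$ now give

$$B_0=\int\Big[(r\theta')^2\Big(\frac P{r\theta'}\Big)'^{\,2}+\frac{2fh}{r\theta'}P^2+f^2R'^2\Big]r\,dr,$$

$$B_1=\int\Big[\theta'^2\Big(\frac P{\theta'}\Big)'^{\,2}+\frac{f^2}{r^2}(rR)'^{\,2}+\frac{2fh\theta'}{r^3}\Big(\frac P{\theta'}-rR\Big)^2\Big]r\,dr,$$

$$B_k\ge B_1+(k-1)^2\int\frac{P^2+f^2R^2}{r}\,dr\qquad(k\ge2).$$

Logarithmic cutoffs at zero and infinity show that such fields are dense for the norm $\|w\|+\|w\|_{L^2(|y|<1)}$. By Fatou's lemma the right sides remain lower bounds in general. This gives positivity and identifies the kernel.

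Far from the core $V_1\to1$, and the mixed term decays exponentially. Near the core the principal part is $|\nabla w|^2$. So $B$ differs from the square of an equivalent norm by a compact form, and is coercive modulo its kernel. The functional $\int w_3\nabla\kappa$ is injective on the translations. This proves (2.6).

For (2.7), put $\tilde m=Q+u$ and $j(m)=\mathrm{Im}(\bar\psi\nabla\psi)$. Then

$$|\nabla m|^2=|\nabla\tilde m|^2+2\nabla\Phi\cdot j(\tilde m)+|\psi|^2|\nabla\Phi|^2 .$$

The term $\nabla\Phi\cdot j(Q)$ integrates to zero on circles about $X$. From $-\Delta Q+he_3=\mu Q$ and $2Q\cdot u=-|u|^2$ one gets exactly

$$E(\tilde m)=\frac12\int\big(|\nabla u|^2+u_3^2-\mu|u|^2\big).$$

Substitute $u=u_T+\nu Q$, and use $Q\cdot\nabla u_T=-u_T\cdot\nabla Q$ and $|\nabla\nu|\le|u||\nabla u|$. Apart from (2.5) and $|\nabla\nu|^2$, every term is bounded by a multiple of $(|u|+|\nabla\Phi|)\,|u|\,(|u|+|\nabla u|+|\nabla\Phi|)$. Its integral is $O(d^3)$ by Sobolev's inequality.

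For (2.8), let $c$ attain $[v](x)$. Then $\Phi-c=O(\delta(x))$ on $\mathbb B_2(x)$, and in $H^1$ of that disc

$$R_{-c}m-Q=(v-ce_\parallel)+\nu Q+O(\delta(x)^2).$$

The best angles of two substantially overlapping discs differ by at most a constant times their deviations. Hence $\delta(x)^2$ is bounded by a constant times the integral, over $\mathbb B_5(x)$, of the squared deviations on discs of radius 2. Integration gives (2.8). The same comparison gives $\delta\lesssim d$ everywhere, and $\delta\lesssim D$ for $|x|\le3/\epsilon$.

### A.2 Proof of Lemma 2

The field equation is

$$\dot\psi=i\big(n\Delta\psi-\psi\Delta n+(n+\epsilon V)\psi\big),\qquad\dot n=\nabla\cdot\big(j(m)-j(Q)\big).$$

Differentiating $(\nabla\kappa*n)(X)=0$ gives $|\dot X|\lesssim\delta(X)\lesssim D$.

Near a point $x$, rotate by the best constant angle and expand in $(\psi',n')$. Up to linear terms with coefficients $O(\langle x\rangle^{-2})$, the linear part of $\bar\Psi\dot\psi$ is $i(1-\Delta)n'$. To the same accuracy, the linear part of $j(m)-j(Q)$ is $\nabla\mathrm{Im}(\bar\Psi\psi')$; here one uses $2\mathrm{Re}(\bar\Psi\psi')=-2hn'-|\psi'|^2-n'^2$.

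The nonlinear terms are $O(\delta^2)$ after convolution with $\kappa$, because $n'\Delta\psi'-\psi'\Delta n'$ is a divergence. The motion of $\Psi$ contributes $-\dot X^\perp\cdot g^0+O(D\langle x\rangle^{-2}+D\delta\langle x\rangle^{-1})$ to $\dot\Phi$. The motion of $h$ contributes $\nabla\cdot(\dot X\,\kappa*h)$ to $\dot{\bar n}$. Finally, $\delta\langle x\rangle^{-2}$, $D\delta\langle x\rangle^{-1}$ and $\epsilon V$ are all $O(\mathcal E)$. With (2.3), this proves (3.4).

In particular $|\dot\Phi|\lesssim\delta+D/\langle x\rangle$. The mean of $\Phi$ over any disc of radius $\epsilon^{-2}$ therefore changes at the rate $O(\epsilon^{5/2})$. By Poincaré's inequality on dyadic discs, it differs from the central value by $O(\Lambda d)$. This bounds $\Phi$.

The first variation of the guiding centre in the direction $m'$ is

$$2\pi Z_k'=\int m'\cdot\big(m\times(\xi_k\cdot\nabla)m\big),\qquad\xi_k=\nabla^\perp\chi_k.\tag{A.1}$$

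To prove (3.5) I must bound the remainder, although $u$ need not be uniformly small. First, exactly,

$$\int\chi_kq(m)=\int\chi_kq(\tilde m)+\int n\,\xi_k\cdot\nabla\Phi,$$

and replacing $n$ by $h$ costs $O(D^2)$. Second, wherever $\tilde m\ne-Q$, the swept-area formula [14] gives

$$q(\tilde m)-q(Q)=\mathrm{curl}\,\mathcal A,\qquad\mathcal A=\frac{(Q\times\tilde m)\cdot\nabla(Q+\tilde m)}{1+Q\cdot\tilde m}.$$

Let $\vartheta(|u|)$ be a cutoff equal to 1 for $|u|\le1$ and to 0 for $|u|\ge3/2$. Then $q(\tilde m)-q(Q)=\mathrm{curl}(\vartheta\mathcal A)+\varrho$. Both $\varrho$ and $\vartheta\mathcal A-(Q\times u)\cdot\nabla Q$ are $O(|u|^2+|\nabla u|^2)$.

By Fubini's theorem and the one-dimensional Sobolev inequality, $|u|<1$ on all edges of some translate of the unit grid. On each square, $\int\varrho$ is then $4\pi$ times a degree. Being $O(d^2)$, it vanishes. Since $|\nabla\chi_k|\lesssim1$, it follows that $\int\chi_k\varrho=O(D^2)$. Hence

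$$2\pi(Z-X)_k=\Omega(v,\xi_k\cdot\nabla Q)+O(D^2).$$

For $|x|>1$ one has $\xi_k\cdot x^\perp/|x|^2=g_k$. Recentring the cutoff at $X$ costs $O(\epsilon D)$, which gives the first equality in (3.5). For the second, $p_k-g_ke_\uparrow$ decays exponentially and integrates to zero against $e_\parallel$, while $g(x-X)-\kappa*g=O(\langle x\rangle^{-2})$.

Putting $m'=m\times\mathcal T$ in (A.1) and using $\nabla\cdot\xi_k=0$ gives

$$2\pi\dot Z_k=\epsilon\int n\,\xi_k\cdot\nabla V-\int\partial_i\xi_{kj}\;\partial_im\cdot\partial_jm .$$

The last integral vanishes for $m=Q$. It is supported where $1\le\epsilon|x|\le2$. There, with $\phi$ the polar angle about the origin, (2.3) gives

$$\kappa*(\partial_im\cdot\partial_jm-\partial_iQ\cdot\partial_jQ)=\partial_i\phi\,\partial_j\Phi+\partial_j\phi\,\partial_i\Phi+O(\delta^2+\epsilon^2\delta).$$

Since $|\nabla^l\xi_k|\lesssim\epsilon^l$ and $D\ge\epsilon$, this remainder and the insertion of $\kappa$ both cost $O(\epsilon D^2)$. Integration by parts turns the main term into $\int_{|x|>1}\Phi\,\Delta(\xi_k\cdot\nabla\phi)=-\int\Phi\,\Delta g_k^\infty$. This proves (3.6).

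### A.3 Proof of Lemma 3

At large $r$, $L(\beta e_\uparrow)=[(1-\Delta-r^{-2})\beta]e_\uparrow$, up to terms with exponentially small coefficients. Hence

$$s^0=V(Y+y)e_\uparrow+Q\times(F(Y)\cdot\nabla Q)+L\big[(F(Y)^\perp\cdot g^0)e_\uparrow\big]$$

equals $O(r^{-3})e_\uparrow+O(e^{-cr})$. It is orthogonal to $e_\parallel$. It is also orthogonal to $\partial_kQ$, because $-\partial_kU+\Omega(\partial_kQ,F\cdot\nabla Q)=0$. By Lemma 1 and the Lax–Milgram theorem, $Lz^0=s^0$ has a solution of finite norm, which is smooth by elliptic regularity.

Its angular components satisfy $(-\Delta+V_1)a=O(r^{-3})$ and $\Delta\varphi=O(e^{-cr})$ at large $r$. The maximum principle gives $a=O(r^{-3})$. Since $\nabla\varphi\in L^2$, the multipole expansion gives $\varphi=c_0+c_1\cdot y/r^2+O(r^{-2})$. Subtracting elements of the kernel removes $c_0$ and $c_1$, and interior estimates bound the gradients. The construction is linear in $s^0$, so it may be differentiated in $Y$. Finally,

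$$Lz_Y-s_Y=(L-1)\big[(F^\perp\cdot g^\infty)e_\uparrow\big].$$

This is $O(r^{-3})e_\uparrow$ on $r\ge1/\epsilon$, up to exponentially small terms. It annihilates $e_\parallel$ and has dual norm $O(\epsilon^2)$.

For (3.13), rotate the field equation by $R_{-\Phi}$. With $\mathcal D=\nabla+\nabla\Phi\,e_3\times$, it becomes

$$\dot u+\dot\Phi\,e_3\times\tilde m-\dot X\cdot\nabla Q=\mathcal D\cdot(\tilde m\times\mathcal D\tilde m)-(n+\epsilon V)\,\tilde m\times e_3 .$$

The linear part of the right side is $-Q\times(Lv+\epsilon Ve_\uparrow)$. Pair the equation with $\zeta\times Q$ and integrate the divergence by parts. Every term then contains at most one derivative of $u$. The nonlinear terms are therefore bounded by

$$C\int(|\zeta|+|\nabla\zeta|)\big(|u|^2+|\nabla u|^2+|\nabla\Phi|^2+|\dot\Phi||u|+\epsilon|V||u|\big)\lesssim\epsilon^2D^2 .$$

Here I used $|\nabla\zeta|\lesssim\epsilon^2\langle x\rangle^{-2}$ and $|\zeta|\lesssim\epsilon^2\langle x\rangle^{-1}$, the latter improving to $\epsilon^2|x|^{-2}$ for $|x|>3/\epsilon$.

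Differentiating (2.4) also produces the transport term

$$-\dot X_k\int\big[\partial_k(\zeta\times Q)\cdot u-\zeta_3\,\partial_k\Phi\big]=O(\epsilon^2\sqrt\Lambda D^2).$$

The remaining terms are those displayed in (3.13).

### A.4 Proof of Lemma 4

The fields satisfy $(\partial_t^2-\Delta)n_r=-2\pi\sigma\cdot\nabla\kappa$ and $(\partial_t^2-\Delta)\Phi_r=-\dot\sigma\cdot g^0$. The first equation gives the support of $n_r$. The free wave with data $(0,x/r^2)$ is

$$\mathcal G(x,t)=\frac x{r^2}\Big(t-\sqrt{(t^2-r^2)_+}\Big),\qquad|\nabla_{t,x}\mathcal G|\lesssim|t^2-r^2|^{-1/2}.$$

Thus $\int_0^T|\kappa*\nabla_{t,x}\mathcal G|\,dt\lesssim\log(2+T)$, uniformly in $x$. Duhamel's formula gives the pointwise bounds. Integration by parts gives (3.15), so $\dot W=\tilde O(\epsilon^3)$. This identity and its analogues for time derivatives give the energy bounds.

To evaluate $W(t)$, switch $\sigma$ off linearly during $[t,t+1/\epsilon]$. The bound on $\dot W$ uses only $\sigma$ and $\dot\sigma$, so the energy changes by $\tilde O(\epsilon^2)$. Write the modified source as $\epsilon\Sigma(\epsilon t')$. The function $\Sigma$ is bounded and Lipschitz, with support of length $O(1/\epsilon)$.

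In Fourier space,

$$(\partial_t+i|k|)\big(|k|\hat\Phi_r+i\hat n_r\big)=2\pi i\,\hat\kappa(k)\,\sigma\cdot k/|k| .$$

By Plancherel's theorem the final energy is

$$\frac\pi2\epsilon^2\int_0^\infty k\,\hat\kappa(\epsilon k)^2\,|\hat\Sigma(k)|^2\,dk .$$

Replacing $\hat\kappa$ by 1 costs $O(\epsilon^3\|\Sigma'\|_2^2)=O(\epsilon^2)$. A second use of Plancherel's theorem gives

$$W(t)=\frac\pi4\epsilon^2\iint\frac{|\Sigma(\tau+\lambda)-\Sigma(\tau)|^2}{\lambda^2}\,d\lambda\,d\tau+\tilde O(\epsilon^2).$$

In the double integral, the region $|\lambda|>M$ contributes $O(1/\epsilon M)$. Values of $\tau$ within $M+1$ of $0$ or $\epsilon t$ contribute $O(M)$. In the remaining part of the support, $\Sigma=F(Y)^\perp$.

By (3.10), $dY/d\tau=F(Y)+\tilde O(\epsilon^{1/2})$ in the scaled time. Variation of constants gives

$$|Y(\tau+\lambda)-\mathcal F_\lambda Y(\tau)|\le\tilde O(\epsilon^{1/2})\,|\lambda|\,A(M).$$

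Also $|Y-X|=\tilde O(\epsilon^{1/2})$, and $|F(\mathcal F_\lambda x)-F(x)|^2$ has Lipschitz constant $O(\min(1,\lambda^2)A(M))$ in $x$. The inner integral over $|\lambda|\le M$ is therefore $\frac4\pi\Gamma(X)+O(1/M)+\tilde O(\epsilon^{1/2})A(M)$. This proves (3.16).

### A.5 Gilbert damping and global solutions

For $\alpha>0$ one has $\dot H=-\alpha\|\mathcal T\|_2^2$. The proof used only $H(t)\le H(0)$. Trapping is therefore unchanged, and $\alpha\int\|\mathcal T\|_2^2\,dt\lesssim\epsilon$.

After one integration by parts, the damping adds $O(\alpha\delta+\alpha\epsilon\langle x\rangle^{-2})$ to each equation in (3.4). It adds $O(\alpha D)$ to $\dot X$, $O(\alpha D_j)$ to $\dot\ell_j$, and $O(\alpha)$ to $\dot K$ and to (3.13). All of these lie within the stated errors.

By (A.1), it adds $O(\alpha\sqrt\Lambda\|\mathcal T\|_2)$ to $\dot Z$. The time integral of this term is $O(\sqrt{\alpha\Lambda\epsilon t})=O(\epsilon^2)$. Subtract that integral from $Z$. Then (3.6) is restored and (3.5) remains valid, so the rest of the proof applies.

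For $\alpha>0$ the equation is parabolic. I use the standard continuation criterion: a smooth solution extends past a finite time if its exchange energy on all discs of some fixed radius stays below an absolute constant ([15]; for the anisotropic equation see Section 3 of the second paper in [7]). Here the energy on a disc of radius $R\le1$ is $O(R^2+d^2)$. Hence $T_*=\infty$.

Finally, let $\alpha\to0$ at fixed $\epsilon$. The solutions are bounded in $H^1_{\rm loc}$, and their time derivatives in $H^{-2}_{\rm loc}$. A subsequence converges in $L^2_{\rm loc}$, locally uniformly in time. Since $m\times\Delta m=\nabla\cdot(m\times\nabla m)$, the limit is a global weak solution with $\alpha=0$. The centres converge locally uniformly and $d$ is lower semicontinuous, so the bounds in (a) and (c) pass to the limit.
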